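\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{halvingtheorem}{Halving Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\cost}{\operatorname{cost}}

\begin{document}
\title{Hollow bodies and the number $\sqrt{n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  How wide, in the Euclidean sense, can a convex body in $\R^n$ be if
  its interior avoids $\Z^n$? In 1981, McMullen and Wills placed the
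  answer $\omega_n$ between roughly $(1+\sqrt2)\sqrt n$ and $n+1$. The
  subspace flatness theorem, even in its optimal form, narrows this
  gap only to a factor $\log n$. We determine the order of growth:
  $\omega_n\le 51\sqrt n$, and $\omega_n/\sqrt n$ converges.

  The proof cuts down log canonical centers on the algebraic torus,
  and accounts separately for each halving of their dimension.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

\subsection{Where the question comes from}
Place an equilateral triangle on the horizontal axis so that its other
two sides pass through $(0,1)$ and $(1,1)$. There is no integer point
inside, and the height is $1+\sqrt3/2$. Scott~\cite{Scott} proved in
1973 that no planar convex body without interior integer points is
wider.

McMullen and Wills~\cite{MW} asked the same question in $\R^n$. They
constructed regular simplices of width $(1+\sqrt2)\sqrt n-O(1)$, and
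they proved the upper bound $n+1$. We will see that their simplices
have the right order of magnitude.

\subsection{Hollow bodies}
A \emph{body} is a compact convex set $K\subset\R^n$ with interior
points. It is \emph{hollow} if none of these belongs to $\Z^n$. The
\emph{width} $w=w(K)$ is the least Euclidean distance between two
parallel hyperplanes that enclose $K$. Equivalently, it is the radius
of the largest ball about the origin inside $K-K$. All directions
compete, and they are measured with unit vectors, so this is not the
lattice width. Put
\[
  \omega_n=\sup\{\,w(K) : K\subset\R^n \text{ a hollow body}\,\}.
\]

\begin{theorem}\label{thm:main}
  For all $n\ge1$ we have $\sqrt n\le\omega_n\le51\sqrt n$. The
  sequence $\omega_n/\sqrt n$ converges to its supremum, which lies
  between $1+\sqrt2$ and $51$.
\end{theorem}

The lower bounds are classical. Our contribution is the upper bound,
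and with it the convergence.

\subsection{Lattice projections}\label{sec:projections}
A \emph{lattice projection of rank $d$} is a linear map
$\Pi\colon\R^n\to\R^d$ with $\Pi(\Z^n)=\Z^d$. For $1\le d\le n$ we
measure the smallest such shadow of $K$ by
\[
  \nu_d(K)=\inf_\Pi\ \bigl(d!\,\vol\Pi(K)\bigr)^{1/d}.
\]

Kannan and Lov\'asz~\cite{KL} showed that every hollow body has a
small shadow: $(\vol\Pi(K))^{1/d}\le r(n)$ for some $d$ and $\Pi$.
They had $r(n)=n$, and an example where $r(n)$ must be at least
$1+\frac12+\dots+\frac1n$. Statements of this form are called subspace
flatness theorems. Reis and Rothvoss~\cite{RR} reached
$r(n)=O(\log^3n)$, and Letwin, Reis and Rothvoss~\cite{LRR} reached
$O(\log^{3/2}n)$. The optimal order $O(\log n)$ is the subject of the
very recent preprint~\cite{Flat}.

Together with Lemma~\ref{lemma:volume} below, a subspace flatness
theorem yields $\omega_n=O(r(n)\sqrt n)$. This route therefore ends at
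$\sqrt n\log n$. To get past it, we use an inequality in which each
rank $d$, up to a factor two, has a term of its own. For the Euclidean
width these terms decay geometrically, and the logarithm disappears.

The theorems of~\cite{Flat} also come from an underlying estimate for
the covering radius. We have not compared that estimate with our
auxiliary inequality. It may well serve in its place, and we claim no
priority for the inequality itself. We prove it in full, and we use no
result from \cite{KL,RR,LRR,Flat}.

\subsection{What algebraic geometry has to offer}
The interior lattice points of a rational polytope form a basis for
the sections of an adjoint line bundle on a toric variety. Ambro and
Ito~\cite{AI} used this to prove a flatness theorem by way of Seshadri
constants.

The work on Fujita's conjecture provides a machine for producing such
sections~\cite{AS,Helmke,Kawamata}. One builds a divisor which is very
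singular along a subvariety, called a center, and then shrinks this
center to a point. We follow Helmke~\cite{Helmke}, whose method was
further developed by Ghidelli and Lacini~\cite{GL}. Its weak spot is
that small centers may have large multiplicity. But we do not care
where our section is nonzero. So whenever the dimension of the center
has been halved, we may start afresh at a smooth point of it. Passing
to general points in order to prove nonvanishing is familiar from the
work of Koll\'ar~\cite{Kollar}.

\section{Examples}\label{sec:examples}
The ball through the vertices of the unit cube is hollow, so
$\omega_n\ge\sqrt n$. No larger ball is hollow. A centrally symmetric
body of width $w$ contains a ball of diameter $w$, so among symmetric
bodies $\sqrt n$ is the exact answer.

Without symmetry, a wide body need not contain a large ball. Let
$N=n+1$ and $s>0$, and consider the regular simplex
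\[
  S=\{\,y\in H : y_i\ge-s \text{ for all } i\,\},\qquad
  H=\{\,y\in\R^N : \textstyle\sum y_i=0\,\}.
\]
Its extent in the direction of a unit vector $u\in H$ is
$sN(\max u_i-\min u_i)$. The $u_i$ have mean $0$ and variance $1/N$,
so their range is at least $2/\sqrt N$. Hence
\begin{equation}\label{eq:simplex}
  w(S)\ \ge\ 2s\sqrt N\ =\ 2\rho\sqrt n ,
\end{equation}
where $\rho=s\sqrt{N/n}$ is the inradius. The constraint
$\rho\le\sqrt n/2$ alone thus leaves room for widths of order $n$.

How large can $S$ be and still avoid a cubic lattice? Here is a short
derivation of the known lower bound in a convenient range of
dimensions.

\begin{proposition}[McMullen and Wills~\cite{MW}]\label{prop:haar}
  If $N=n+1$ is a power of two, then
  $\omega_n\ge(1+\sqrt2)(\sqrt N-1)$.
\end{proposition}

\begin{proof}
  Let $N=2^k$, and bisect $\{1,\dots,N\}$ repeatedly. For each of the
  $n$ resulting intervals $G$ with $|G|\ge2$, let $h_G\in H$ have
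  entries $|G|^{-1/2}$ on the left half of $G$, entries $-|G|^{-1/2}$
  on the right half, and zeros elsewhere. These vectors are an
  orthonormal basis of $H$. So the points $y=\sum(z_G+\frac12)h_G$
  with $z_G\in\Z$ form a congruent copy of $\Z^n$.

  Given such a point, start with the whole interval, and always pass
  to the half of $G$ on which $(z_G+\frac12)h_G$ is negative. We arrive
  at an index $i$ with $y_i\le-s$, where
  \[
    2s=\sum_{j=1}^k2^{-j/2}=(1+\sqrt2)(1-N^{-1/2}).
  \]
  For this $s$ the simplex $S$ is hollow. Now use~\eqref{eq:simplex}.
\end{proof}

Examples can be combined. Codenotti and Santos~\cite{CS} used direct
sums of hollow bodies to add lattice widths. Euclidean widths add as
in the theorem of Pythagoras.

\begin{proposition}\label{prop:sum}
  $\omega_{m+n}^2\ge\omega_m^2+\omega_n^2$.
\end{proposition}

\begin{proof}
  Let $K_1\subset\R^m$ and $K_2\subset\R^n$ be hollow, of widths $w_1$
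  and $w_2$. Choose interior points $c_i$, and let $\gamma_i$ be the
  gauge function of $K_i-c_i$. Put $W^2=w_1^2+w_2^2$ and
  $\lambda_i=w_i^2/W^2$. The body
  \[
    K=\{\,(x_1,x_2) : \lambda_1\gamma_1(x_1-c_1)
    +\lambda_2\gamma_2(x_2-c_2)\le1\,\}
  \]
  is hollow, because both gauges are at least $1$ at a lattice point.
  It contains a translate of $K_i/\lambda_i$ for $i=1,2$. Every unit
  vector $(u_1,u_2)$ has $|u_i|\ge w_i/W$ for some $i$. The extent of
  $K$ in this direction is then at least $w_i|u_i|/\lambda_i\ge W$.
\end{proof}

\section{A proof of $w\le51\sqrt n$}\label{sec:proof}
We play two facts against each other: hollow bodies have small
shadows, and wide bodies have large ones. The first fact takes the
following form, to be proved in Section~\ref{sec:halving}.

\begin{halvingtheorem}
  Let $K\subset\R^n$ be a hollow body. Then there are positive
  integers $m_0,\dots,m_r$ and $d_0,\dots,d_r$ with
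  \begin{equation}\label{eq:sequence}
    m_0=n,\qquad m_{j+1}\le m_j/2,\qquad m_j/2<d_j\le m_j,
  \end{equation}
  such that
  \begin{equation}\label{eq:halving}
    \sum_{j=0}^r\frac{4\,m_j}{\nu_{d_j}(K)}\ \ge\ 1 .
  \end{equation}
\end{halvingtheorem}

\subsection{From width to volume}
For the second fact we need the inequality of Rogers and
Shephard~\cite{RS}: every body $C\subset\R^d$ satisfies
\[
  \vol(C-C)\ \le\ \binom{2d}{d}\vol C\ \le\ 4^d\vol C .
\]

\begin{lemma}\label{lemma:volume}
  A body $K\subset\R^n$ of width $w$ has
  $\nu_d(K)\ge0.38\,w\sqrt d$ for $1\le d\le n$.
\end{lemma}

\begin{proof}
  A lattice projection $\Pi$ of rank $d$ is given by an integer matrix
  with a nonzero $d\times d$ minor. On the corresponding coordinate
  subspace, $\Pi$ does not decrease volumes. As $K-K$ contains the
  ball of radius $w$, we get $\vol\Pi(K-K)\ge\kappa_dw^d$, where
  $\kappa_d=\pi^{d/2}/\Gamma(\frac d2+1)$. By Rogers and Shephard,
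  $\nu_d(K)\ge(d!\,\kappa_d)^{1/d}\,w/4$.

  Now use the duplication formula, Stirling's bound
  $\Gamma(z)\ge\sqrt{2\pi}\,z^{z-1/2}e^{-z}$, and $(1+1/d)^d\ge2$:
  \[
    d!\,\kappa_d
    =\frac{(4\pi)^{d/2}}{\sqrt\pi}\,\Gamma\Bigl(\frac{d+1}2\Bigr)
    \ge\sqrt{\frac2e}\,\Bigl(\frac{2\pi(d+1)}{e}\Bigr)^{d/2}
    \ge\Bigl(\frac{2\pi d}{e}\Bigr)^{d/2}.
  \]
  Finally, $\sqrt{2\pi/e}>1.52=4\cdot0.38$.
\end{proof}

\subsection{Adding up}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let $K$ be hollow of width $w$. Insert Lemma~\ref{lemma:volume}
  into~\eqref{eq:halving}, and use $d_j>m_j/2$ and $m_j\le2^{-j}n$. We
  obtain
  \[
    w\ \le\ \frac{4\sqrt2}{0.38}\sum_{j=0}^r\sqrt{m_j}
    \ \le\ \frac{4\sqrt2}{0.38\,(1-2^{-1/2})}\,\sqrt n
    \ <\ 51\sqrt n .
  \]
  By Proposition~\ref{prop:sum} and Fekete's lemma, $\omega_n^2/n$
  tends to its supremum. The lower bounds come from the ball and from
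  Proposition~\ref{prop:haar}.
\end{proof}

\subsection{Other norms}
The same argument determines the order of growth for every $\ell_q$
norm with $q<\infty$.

\begin{proposition}\label{prop:lq}
  Let $1\le q<\infty$. If $K\subset\R^n$ is hollow, and $K-K$ contains
  the $\ell_q$ ball of radius $w$ about the origin, then
  $w\le87\,q\,n^{1/q}$. The value $w=n^{1/q}$ occurs.
\end{proposition}

\begin{proof}
  In a coordinate subspace of dimension $d$, the ball contains a cube
  of side $2wd^{-1/q}$. With $d!\ge(d/e)^d$, the proof of
  Lemma~\ref{lemma:volume} gives $\nu_d(K)\ge wd^{1-1/q}/(2e)$. Since
  $1-2^{-1/q}\ge1/(2q)$, inequality~\eqref{eq:halving} yields
  \[
    w\ \le\ 16e\sum_j m_j^{1/q}\ \le\ 32e\,q\,n^{1/q}
    \ <\ 87\,q\,n^{1/q}.
  \]
  For the example, take the $\ell_q$ ball of radius $n^{1/q}/2$ about
  $(\frac12,\dots,\frac12)$.
\end{proof}

\section{Halving the centers}\label{sec:halving}
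We work on the torus $T=(\C^*)^n$, whose regular functions are the
Laurent polynomials in $t_1,\dots,t_n$. For a point $x\in T$, write
$\OO_x$ for the local ring and $\fm$ for its maximal ideal. Our
reference for the following notions is~\cite[Chapter~9]{Laz}.

A \emph{weighted ideal} is a formal product
$B=\fa_1^{c_1}\cdots\fa_l^{c_l}$ of nonzero ideals with real exponents
$c_i\ge0$. If the ideals are principal and the exponents rational,
then $B$ is an effective $\Q$-divisor written multiplicatively. In
this case we just call it a \emph{divisor}.

Let $E$ be a prime divisor on a smooth variety $T'$ with a proper
birational morphism to $T$. It has a valuation $v_E$ and a log
discrepancy $A_E\ge1$, which is one plus its coefficient in
$K_{T'/T}$. We say that $E$ \emph{passes over} $x$ if its image
contains $x$. Put $v_E(B)=\sum c_iv_E(\fa_i)$.

\begin{itemize}
\item $B$ is \emph{log canonical}, or \emph{lc}, at $x$ if
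  $v_E(B)\le A_E$ for all $E$ passing over $x$.
\item In this case, the images of those $E$ passing over $x$ which
  have $v_E(B)=A_E$ are the \emph{centers} of $B$ through $x$. It is
  convenient to count $T$ itself as a center, too.
\item The \emph{multiplier ideal} $\J(B)\subseteq\OO_x$ consists of
  all $g$ such that $v_E(g)+A_E>v_E(B)$ for all $E$ passing over $x$.
\end{itemize}

Log canonicity can be tested on the finitely many relevant divisors of
one log resolution. The points where a divisor is lc form an open set,
and only finitely many centers pass through points of this set. We
need three theorems.

\begin{theorem}[Kawamata {\cite[Proposition~1.5]{Kawamata}}]
  \label{thm:minimal}
  If a divisor is lc at $x$, then one of its centers through $x$ is
  contained in all the others.
\end{theorem}

This is the \emph{minimal center} at $x$.

\begin{theorem}[Summation formula; Takagi~\cite{Takagi}, Jow and Miller
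  {\cite[Corollary~2]{JM}}]\label{thm:sum}
  For nonzero ideals $\fa_1,\dots,\fa_l,\fb$ and $c,\beta>0$,
  \[
    \J\bigl((\fa_1+\dots+\fa_l)^c\,\fb^\beta\bigr)
    =\sum_{\substack{\lambda_1+\dots+\lambda_l=c\\ \lambda_i\ge0}}
    \J\bigl(\fa_1^{\lambda_1}\cdots\fa_l^{\lambda_l}\,\fb^\beta\bigr).
  \]
\end{theorem}

Any weighted ideal with rational exponents can play the part of
$\fb^\beta$. If $c=l$, then in each term some $\lambda_i$ is at least
$1$. Since $\J((g))=(g)$, we recover Skoda's theorem:
\begin{equation}\label{eq:skoda}
  \J(\fq^d)\subseteq\fq\quad\text{if $\fq$ is generated by $d$
  elements.}
\end{equation}

\begin{theorem}[Nadel vanishing {\cite[Section~9.4.B]{Laz}}]
  \label{thm:nadel}
  Let $X$ be a smooth complex projective variety, $D$ an effective
  $\Q$-divisor with multiplier ideal sheaf $\J(D)$, and $M$ an
  integral divisor such that $M-D$ is nef and big. Then
  $H^1(X,\OO_X(K_X+M)\otimes\J(D))=0$.
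\end{theorem}

The plan is as follows. Three local lemmas describe a divisor near one
of its centers. Then the polytope enters, and Lemma~\ref{lemma:step}
tells us what it costs to halve the minimal center. Once the center is
a point, Nadel vanishing produces an interior lattice point.

\subsection{Computing modulo a center}
In this subsection, $B$ is a divisor which is lc at $x$, and $Z$ is a
center of $B$ through $x$, with ideal $I\subseteq\fm$. The first lemma
says that in the presence of $B$, ideals matter only modulo $I$.

\begin{lemma}\label{lemma:modulo}
  Let $\fa$ be a nonzero ideal, $C$ a weighted ideal with rational
  exponents, and $c>c'>0$.
  \begin{enumerate}
  \item For all sufficiently small rational $\varepsilon>0$,
    \[
      \J\bigl(B^{1-\varepsilon}(\fa+I)^c\,C\bigr)\ \subseteq\
      \J\bigl(B^{1-\varepsilon}\fa^{c'}C\bigr)+I .
    \]
  \item If $B\,(\fa+I)^c\,C$ is lc at $x$, then so is $B\,\fa^c\,C$.
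  \end{enumerate}
\end{lemma}

\begin{proof}
  For $Z=T$ we have $I=0$, and both claims are clear. Otherwise choose
  $E$ with image $Z$ and $v_E(B)=A_E$. Then $v_E(I)\ge1$.

  (1) Let $\varepsilon A_E\le c-c'$. By Theorem~\ref{thm:sum}, the
  left hand side is the sum of the ideals
  $\J(B^{1-\varepsilon}\fa^\lambda I^\mu C)$ with $\lambda+\mu=c$. The
  terms with $\lambda\ge c'$ lie in $\J(B^{1-\varepsilon}\fa^{c'}C)$.
  The others have $\mu>\varepsilon A_E$. An element $g$ of such a term
  satisfies $v_E(g)+A_E>(1-\varepsilon)A_E+\mu>A_E$. So $v_E(g)>0$,
  which means $g\in I$.

  (2) Fix a rational $0<\eta<\frac12$. Lowering all exponents of an lc
  weighted ideal makes the inequalities strict. Hence
  \[
    1\in\J\bigl(B^{1-\varepsilon}(\fa+I)^{(1-\eta)c}\,C^{1-\eta}\bigr).
  \]
  As $I\subseteq\fm$, part (1) gives
  $1\in\J(B^{1-\varepsilon}\fa^{(1-2\eta)c}\,C^{1-\eta})$ for small
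  $\varepsilon$. In each of the resulting inequalities, let first
  $\varepsilon$ and then $\eta$ tend to $0$.
\end{proof}

The next two lemmas are versions of results of Helmke
\cite[Theorem~4.3 and Proposition~3.2]{Helmke}. It matters for us that
the multiplicity bound involves $m$ rather than $n$, so we include
proofs.

\begin{lemma}\label{lemma:mult}
  Suppose that $Z$ has dimension $d\ge1$ and lies in a subvariety of
  dimension $m$ which is smooth at $x$. Then
  $\mult_xZ\le\binom md$.
\end{lemma}

\begin{proof}
  Let $\fq$ be generated by $d$ general linear combinations of
  generators of $\fm$. In $\OO_x/I$ it becomes a parameter ideal and a
  reduction of the maximal ideal. Consequently
  \cite[Theorems~14.10, 14.13, 14.14]{Matsumura},
  \[
    \mult_xZ\le\dim_\C\OO_x/(\fq+I),\qquad\text{and}\qquad
    \fm^p\subseteq\fq\,\fm^{p-1}+I
  \]
  for some $p\ge1$. By this inclusion, each $E$ passing over $x$ has
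  $v_E(\fm)\ge v_E(\fq)$ or $p\,v_E(\fm)\ge v_E(I)$. In both cases,
  $p\,v_E(\fm)\ge v_E(\fq^p+I)$. We also have
  $A_E>(1-\varepsilon)v_E(B)$. This gives the first of the inclusions
  \[
    \fm^{d+1}\ \subseteq\
    \J\bigl(B^{1-\varepsilon}(\fq^p+I)^{(d+1)/p}\bigr)\ \subseteq\
    \J(\fq^d)+I\ \subseteq\ \fq+I .
  \]
  The second holds for small $\varepsilon$ by
  Lemma~\ref{lemma:modulo}(1) with $c'=d/p$, and the third
  is~\eqref{eq:skoda}.

  The cotangent space of $Z$ at $x$ has dimension at most $m$, and the
  $d$ generators of $\fq$ are linearly independent in it. So
  $\OO_x/(\fq+I)$ is spanned by the monomials of degree at most $d$ in
  $m-d$ elements. There are $\binom md$ of these.
\end{proof}

Helmke's \emph{deficit} measures how much more vanishing at $x$ the
divisor $B$ can take:
\[
  \delta(B)=\sup\{\,s\ge0 : B\,\fm^s\text{ is lc at }x\,\}.
\]

\begin{lemma}\label{lemma:deficit}\mbox{}
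  \begin{enumerate}
  \item If $Z$ is smooth at $x$ of dimension $m\ge1$, then
    $\delta(B)\le m$.
  \item Let $0\ne f\in\fm^j+I$, and let $c>0$ be rational. If $Bf^c$
    is lc at $x$, then $\delta(Bf^c)\le\delta(B)-cj$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (1) Write $\fm=\fq+I$, where $\fq$ has $m$ generators. Suppose that
  $B\,\fm^s$ is lc at $x$ for some $s>m$. By
  Lemma~\ref{lemma:modulo}(2), so is $\fq^s$. Then $1\in\J(\fq^m)$,
  against~\eqref{eq:skoda}.

  (2) Let $s\ge0$ be rational with $Bf^c\,\fm^s$ lc at $x$. Then
  $B\,(\fm^j+I)^c\,\fm^s$ is lc at $x$. By
  Lemma~\ref{lemma:modulo}(2), so is $B\,\fm^{cj+s}$.
\end{proof}

\subsection{Paying with a polytope}
From now on, $P\subset\R^n$ is an $n$-dimensional polytope with
rational vertices. Our divisors will be given as products
$B=f_1^{c_1}\cdots f_l^{c_l}$, where $f_i$ is a Laurent polynomial
whose exponents lie in $k_iP$ for a positive integer $k_i$. For such a
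product we put
\[
  \cost(B)=c_1k_1+\dots+c_lk_l .
\]
Large shadows make it cheap to vanish to high order. This is true on
every subvariety of $T$, and not only on subtori.

\begin{lemma}\label{lemma:count}
  Let $Z\subseteq T$ be an irreducible subvariety of dimension $d\ge1$
  through $x$, with ideal $I\subseteq\OO_x$. Let
  $0<\tau<\nu_d(P)/(\mult_xZ)^{1/d}$. For large $k$ there is a Laurent
  polynomial $f$ with exponents in $kP$ such that $f\notin I$ and
  $f\in\fm^{\lceil k\tau\rceil}+I$.
\end{lemma}

\begin{proof}
  After renumbering, $t_1,\dots,t_d$ is a transcendence basis of the
  function field $\C(Z)$. The lexicographic monomial valuation of
  $\C(t_1,\dots,t_d)$ has value group $\Z^d$. Extend it to a valuation
  $v$ of the finite extension $\C(Z)$, with values in $\Q^d$. Then
  $u\mapsto v(t^u|_Z)$ is a homomorphism from $\Z^n$ onto a free
  abelian group of rank $d$. Choosing a basis of that group, we obtain
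  a lattice projection $\Pi$ of rank $d$.

  Functions with distinct values are linearly independent over $\C$.
  So the monomials with exponents in $kP$ span a space of functions on
  $Z$ whose dimension is at least $|\Pi(kP\cap\Z^n)|$.

  There is a constant $R$ such that, for all $z\in\Z^d$, each point of
  $\Pi^{-1}(z)$ lies within distance $R$ of $\Pi^{-1}(z)\cap\Z^n$. If
  $P'$ is a body in the interior of $P$, it follows that
  $\Pi(kP\cap\Z^n)$ contains $k\Pi(P')\cap\Z^d$ for large $k$. Letting
  $P'$ approach $P$, we find
  \[
    \liminf_{k\to\infty}\frac{|\Pi(kP\cap\Z^n)|}{k^d}
    \ \ge\ \vol\Pi(P)\ \ge\ \frac{\nu_d(P)^d}{d!}.
  \]
  On the other hand, by the definition of multiplicity,
  \[
    \lim_{k\to\infty}
    \frac{\dim_\C\OO_x/(\fm^{\lceil k\tau\rceil}+I)}{k^d}
    \ =\ \frac{\tau^d\mult_xZ}{d!},
  \]
  which is smaller. Hence, for large $k$, some nonzero function in our
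  space maps to zero in this quotient.
\end{proof}

Everything is now in place for the main step.

\begin{lemma}\label{lemma:step}
  Suppose that the divisor $B$ is lc at some point, with a minimal
  center of dimension $m\ge1$. Then there is a divisor $B'$ which is
  lc at some point, with a minimal center of dimension at most $m/2$,
  such that
  \[
    \cost(B')\le\cost(B)+\frac{4m}{\nu},\qquad\text{where}\quad
    \nu=\min_{m/2<d\le m}\nu_d(P).
  \]
\end{lemma}

\begin{proof}
  Call the given minimal center $Y$. We first move to a general point
  $x$ of $Y$. There $B$ is lc, $Y$ is smooth, and every center through
  $x$ contains $Y$. So $Y$ is the minimal center at $x$ as well, and
  Lemma~\ref{lemma:deficit}(1) gives $\delta(B)\le m$. The point $x$
  stays fixed for the rest of the proof. Put $\tau=\nu/4$, which is
  positive by Lemma~\ref{lemma:volume}.

  Start with $B_0=B$. Suppose that $B_i$ is lc at $x$, with minimal
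  center $Z_i\subseteq Y$ of dimension $d>m/2$. By
  Lemma~\ref{lemma:mult},
  \[
    \mult_xZ_i\ \le\ \binom md\ \le\ 2^m\ <\ 4^d .
  \]
  So Lemma~\ref{lemma:count} applies to $Z_i$ and $\tau$, and provides
  $k$ and $f$. Note that $f(x)=0$.

  Let $c$ be the largest number such that $B_if^c$ is lc at $x$. On a
  log resolution of $B_if$, it is the minimum of
  $(A_E-v_E(B_i))/v_E(f)$ over the finitely many $E$ which pass over
  $x$ and have $v_E(f)>0$. None of the numerators is zero: every
  center of $B_i$ through $x$ contains $Z_i$, so $f$ does not vanish
  identically on it. Thus $c$ is positive and rational. Put
  $B_{i+1}=B_if^c$.

  Then $Z_i$ is still a center of $B_{i+1}$, and there is a new center
  through $x$ inside $\{f=0\}$. By Theorem~\ref{thm:minimal}, the
  minimal center $Z_{i+1}$ lies in both, so it is strictly smaller
  than $Z_i$. By Lemma~\ref{lemma:deficit}(2),
  \[
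    \cost(B_{i+1})-\cost(B_i)\ =\ ck\ \le\
    \frac{c\,\lceil k\tau\rceil}{\tau}\ \le\
    \frac{\delta(B_i)-\delta(B_{i+1})}{\tau}.
  \]
  Stop as soon as the dimension is at most $m/2$. Deficits are
  nonnegative, so the costs we have added sum to at most
  $\delta(B)/\tau\le4m/\nu$.
\end{proof}

\subsection{From a center to a lattice point}
The last lemma is the usual application of Nadel vanishing, read
through the toric dictionary~\cite{Fulton}.

\begin{lemma}\label{lemma:point}
  Suppose that a divisor $B$ with $\cost(B)<1$ is lc at $x$, with
  minimal center $\{x\}$. Then $P$ has an interior lattice point.
\end{lemma}

\begin{proof}
  We first isolate $x$. Choose $k_0$ such that $k_0P$ contains a
  lattice point $u_0$ together with its $n$ translates by the unit
  vectors. The polynomials $t^{u_0}(t_i-x_i)$ generate the ideal of
  $x$ on $T$, which we also denote by $\fm$. Let $g$ be a general
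  linear combination of them. Choose a rational $0<\eta<1$ with
  $\cost(B)+\eta k_0<1$. There is an $E$ with image $\{x\}$ and
  $v_E(B)=A_E$. Choose a rational $0<\varepsilon\le\eta/A_E$, and put
  $B'=B^{1-\varepsilon}g^\eta$. Then $\cost(B')<1$.

  On a log resolution of $B\,\fm$, the divisor of $g$ is the divisor
  of $\fm$ plus a smooth divisor transversal to everything else, by
  Bertini's theorem. As $\eta<1$, the multiplier ideals of $B'$ and of
  $B^{1-\varepsilon}\fm^\eta$ agree on $T$. The latter is trivial at
  all points other than $x$ where $B$ is lc. It is nontrivial at $x$,
  because $(1-\varepsilon)A_E+\eta\,v_E(\fm)\ge A_E$. So $x$ is an
  isolated zero of the multiplier ideal of $B'$.

  Now we compactify. Let $X\supset T$ be a smooth projective toric
  variety whose fan refines the normal fan of $P$. Let $b_1,b_2,\dots$
  be the primitive generators of its rays, and $D_1,D_2,\dots$ the
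  boundary divisors, so that $K_X=-\sum D_j$. With
  $a_j=-\min_{u\in P}\langle u,b_j\rangle$, the $\Q$-divisor
  $L=\sum a_jD_j$ is nef and big. If $f$ has exponents in $kP$, then
  $\operatorname{div}_X(f)+kL$ is effective. Write
  $B'=\prod f_i^{c_i}$, with the exponents of $f_i$ in $k_iP$, and put
  \[
    D=\sum_ic_i\bigl(\operatorname{div}_X(f_i)+k_iL\bigr)
    +\bigl(\lceil L\rceil-L\bigr).
  \]
  This $\Q$-divisor is effective, and it restricts to $B'$ on $T$.
  Moreover, $\lceil L\rceil-D\sim_\Q(1-\cost(B'))L$ is nef and big.

  By Theorem~\ref{thm:nadel}, every section of
  $\OO_X(K_X+\lceil L\rceil)$ on the zero scheme of $\J(D)$ extends to
  $X$. That scheme has the isolated point $x$, so there is a nonzero
  section to extend. Since $H^0(X,K_X+\lceil L\rceil)$ is spanned by
  monomials, it contains some $t^u$. This means that
  \[
    \langle u,b_j\rangle\ \ge\ 1-\lceil a_j\rceil\ >\ -a_j
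    \qquad\text{for all } j .
  \]
  The $b_j$ include the inner facet normals of $P$. Hence $u$ is an
  interior lattice point.
\end{proof}

\begin{proof}[Proof of the Halving Theorem]
  Suppose that the sum in~\eqref{eq:halving} is less than $1$ for each
  of the finitely many choices allowed by~\eqref{eq:sequence}. For
  every small $\varepsilon>0$ there is a rational polytope
  $P\subseteq K$ which contains a translate of $(1-\varepsilon)K$. It
  has $\nu_d(P)\ge(1-\varepsilon)\nu_d(K)$. So we can choose $P$ such
  that all the sums remain less than $1$ when $K$ is replaced by $P$.

  The empty product is a divisor of cost $0$ with minimal center $T$,
  of dimension $m_0=n$. Apply Lemma~\ref{lemma:step} until the minimal
  center is a point. Let $m_j$ be the dimension at the beginning of
  round $j$, and let $d_j$ attain the minimum $\nu$ in that round.
  These numbers satisfy~\eqref{eq:sequence}, and the final divisor
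  costs at most $\sum_j4m_j/\nu_{d_j}(P)<1$. By
  Lemma~\ref{lemma:point}, $K$ is not hollow.
\end{proof}

\section{Conclusion}

\subsection{What has been shown.}
The problem of McMullen and Wills has the answer $\sqrt n$, up to a
constant factor. In detail:
\begin{itemize}
\item Every convex body in $\R^n$ of width at least $51\sqrt n$ has an
  interior integer point.
\item There is a constant $\omega$ with $1+\sqrt2\le\omega\le51$ such
  that $\omega_n\le\omega\sqrt n$ for all $n$, and
  $\omega_n=(\omega+o(1))\sqrt n$.
\item If widths are measured in the $\ell_q$ norm for a fixed
  $q<\infty$, the order of growth is $n^{1/q}$.
\item By~\eqref{eq:simplex}, a regular simplex of inradius $26$ has an
  interior integer point in every position and in every dimension. A
  ball needs a radius larger than $\sqrt n/2$ for that.
\end{itemize}

\subsection{What remains.}
We have determined the order of $\omega_n$, but not the constant
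$\omega$. The number $51$ is certainly wasteful. We give away a factor
$4$ in the multiplicity bound, and we pay for the full deficit in each
round. The lower bound looks much better. Is $\omega=1+\sqrt2$? And is
$\omega_n$ attained by a regular simplex in every dimension, as it is
in the plane? Our proof passes through volumes of shadows, and it says
nothing about the shape of an extremal body.

\end{document}
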